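\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Stability on the light cone]{Stability on the light cone: Simon's inequality\\ and triviality for $N$-vector ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A measure on $\{0,1,2,\dotsc\}^S$ whose generating function is a limit of stable polynomials is negatively dependent \cite{LV}. We find such measures inside the $O(N)$ ferromagnet, and use them in place of the correlation inequalities that are unknown for large $N$. For every $N$ we obtain a Simon inequality, so that finite susceptibility implies exponential decay. We also show that the $O(N)$ and $|\varphi|^4$ models have only Gaussian scaling limits in dimensions $d\geq6$, whatever the strength of the coupling.
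\end{abstract}

\maketitle

\section{Introduction}

Much of the non-perturbative theory of ferromagnets rests on correlation inequalities, and these tend to disappear as the number $N$ of spin components grows. Simon's inequality \cite{simon,lieb} is one example. It shows that an Ising two-point function which is summable must decay exponentially. Aizenman and Simon \cite{AS} extended it to $N=2,3,4$, using inequalities from \cite{dunlop,KPV} that are known only in that range. A second example is the triviality theorem of Aizenman \cite{aiz} and Fr\"ohlich \cite{fro}: for $N=1,2$ and $d>4$, scaling limits taken from the high-temperature side are Gaussian. For $N=1$ this now includes $d=4$ \cite{ADC}. At weak coupling the renormalization group can treat every $N$ \cite{BBS}. Without a small parameter, both questions have to our knowledge remained open for $N\geq5$.

The zeros of a generating function are another source of inequalities. Borcea, Br\"and\'en and Liggett \cite{BBL} derived negative dependence on $\{0,1\}^n$ from a zero-free half-plane, and Liggett and Vandenberg-Rodes \cite{LV} carried this over to unbounded occupation numbers. On the other hand, the Lee--Yang theorem for all $N$, left open in \cite{LS}, has just been proved \cite{LYa,LYb}. We will see that it produces measures of the kind studied in \cite{LV}.

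Throughout, $N\geq2$. The single-spin measure $\nu$ on $\R^N$ is either the uniform measure on a sphere centered at $0$, or $e^{-\lambda|s|^4-b|s|^2}ds$ with $\lambda>0$ and $b\in\R$. Given a finite set $V$ and couplings $J_{xy}=J_{yx}\geq0$ with $J_{xx}=0$, we write $\la\cdot\ra$ for expectation under the probability measure proportional to
\[\exp\Big(\sum_{\{x,y\}}J_{xy}\,s_x\cdot s_y\Big)\prod_{x\in V}\nu(ds_x),\]
and we put $G_{xy}=\la s^1_xs^1_y\ra$. Our first result is a Simon inequality for all $N$.

\begin{thm}\label{simon}
If $B\subset V$, $u\in B$ and $v\notin B$, then
\[G_{uv}\leq\sum_{x\in B,\ y\notin B}J_{xy}\Big(\sqrt{G_{ux}G_{yv}}+\sqrt{G_{uy}G_{xv}}\Big)^2.\]
\end{thm}

The bound in \cite{AS} has only the term $G_{ux}G_{yv}$, but the extra terms do no harm in the usual applications. Consider nearest-neighbor coupling $J$ on the torus $(\Z/M\Z)^d$. A {\it periodic state} is a limit of these measures, in the sense of all moments, along a sequence of even $M\to\infty$. We write $G(x)=G_{0x}$ and call $\sum_xG(x)$ the susceptibility. On $\Z^d$, $|x|$ is the supremum norm and $\Lambda_R=\{x:|x|\leq R\}$.

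\begin{cor}\label{decay}
In a periodic state, either $G$ decays exponentially, or
\[\sum_{R\leq|x|\leq R+1}G(x)\geq\frac1{4dJ}\quad\mbox{for all }R\geq0.\]
In particular, finite susceptibility implies exponential decay.

For unit spins and $d\geq3$, let $J_c$ be the supremum of those $J$ such that every coupling in $[0,J]$ has a periodic state of finite susceptibility. Then $0<J_c<\infty$, and the susceptibility of periodic states tends to infinity as $J\uparrow J_c$.
\end{cor}

Call a state {\it disordered} if it is a periodic state of finite susceptibility, or a limit in moments of such states with $G(0)>0$. This includes the critical states obtained as $J\uparrow J_c$. For a continuous, compactly supported $f:\R^d\to\R^N$, let
\[\Sigma_L=\Big\la\Big(\sum_{x\in\Lambda_L}s^1_x\Big)^2\Big\ra,\qquad X_L(f)=\Sigma_L^{-1/2}\sum_xf(x/L)\cdot s_x.\]
The last section is devoted to our main result.

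\begin{thm}\label{triv}
Let $d\geq6$ and $N\geq2$. In every disordered state, and for all $L\geq1$,
\[0\leq3-\Sigma_L^{-2}\Big\la\Big(\sum_{x\in\Lambda_L}s^1_x\Big)^4\Big\ra\leq C_d\,L^{-(d-2)/40},\]
where $C_d$ depends only on $d$. Moreover, if $X_L$ is evaluated in a disordered state that may depend arbitrarily on $L$, then for every $f$,
\[\la e^{X_L(f)}\ra-\exp\big(\tfrac12\la X_L(f)^2\ra\big)\longrightarrow0\quad\mbox{as }L\to\infty.\]
\end{thm}

Thus no tuning of $\lambda$, $b$ and $J$ within the disordered states gives a non-Gaussian $N$-component $|\varphi|^4$ field in six or more dimensions. Triviality is expected for $d=4$ and $d=5$ as well. Our argument does not reach those dimensions (see Remark \ref{five}).

\section{Stability and the Lee--Yang Theorem}

We begin with the facts from \cite{LV} that will be used.

\begin{defn}
A polynomial is {\it stable} if it has no zeros at which every variable has positive imaginary part. An entire function is {\it t-stable} if it is a locally uniform limit of real stable polynomials. A probability measure on $\N^V$, where $\N=\{0,1,2,\dotsc\}$, is t-stable if its generating function is.
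\end{defn}

\begin{thm}[Theorem 3.6 and Proposition 3.7 of \cite{LV}]\label{LVthm}
A t-stable measure on $\N^V$ is negatively associated. In particular, distinct coordinates have non-positive covariance. A t-stable measure on $\N$ is the law of a sum of independent Bernoulli variables and a Poisson variable.
\end{thm}

Write $h=(h^1,h^\perp)\in\C\times\C^{N-1}$, and let
\[\Omega=\{h:\Re h^1>|\Im h^\perp|\},\qquad Z(h)=\Big\la\exp\sum_xh_x\cdot s_x\Big\ra.\]
The dot product is bilinear.

\begin{thm}\label{LY}
$Z$ has no zeros in $\Omega^V$. It is a locally uniform limit of real $O(N)$-invariant polynomials with no zeros in $\Omega^V$.
\end{thm}

For the rotor model the first assertion is Theorem 1.1 of \cite{LYa}, and \cite{LYb} treats a class of radial measures. We claim no novelty for it. Since we also need the approximating polynomials, we give a proof. It rescales a multiple root by the square root of time, as in Section 4 of \cite{LV}.

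Recall that a real homogeneous polynomial $p$ on $\R^m$ is {\it hyperbolic} with respect to $c$ if $p(c)\neq0$ and $s\mapsto p(z+sc)$ has only real roots for every real $z$. It is {\it strictly} hyperbolic if these roots are simple whenever $z\notin\R c$. Its {\it cone} $K$ is the component of $\{p\neq0\}$ containing $c$, and $p$ has no zeros in $\R^m+iK$ \cite{garding}. In each degree, the strictly hyperbolic polynomials form an open set, which is dense in the hyperbolic ones \cite{nuij}.

\begin{prop}\label{flow}
Let $\Gamma\subset\R^m$ be a product of open forward light cones. Suppose that $c_0+\sum_{k=1}^ru_kc_k\in\overline\Gamma$ whenever $u\in\R^r$ and $|u|\leq1$, and put $D=\partial_{c_0}^2-\sum_{k=1}^r\partial_{c_k}^2$. If a real polynomial $p$ has no zeros in $\R^m+i\Gamma$, then neither does $p_t=e^{-tD}p$, for any $t\geq0$.
\end{prop}

\begin{proof}
The top homogeneous part of $p_t$ does not depend on $t$. By Hurwitz's theorem we may perturb $c_0$ so that all the vectors $c_0+\sum u_kc_k$ lie in $\Gamma$. Fix an open convex cone $\Gamma'$ containing them, with $\overline{\Gamma'}\setminus\{0\}\subset\Gamma$. It is enough to prove the conclusion for each such $\Gamma'$.

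The top part of $p$ has no zeros in $\Gamma$, again by Hurwitz's theorem. So the homogenization of $p$ is hyperbolic with respect to $(c_0,0)$. Approximating $p$, we may assume that its homogenization is strictly hyperbolic, with $\Gamma'\times\{0\}$ in its cone. Then $p_t$ has no zeros in $\R^m+i\Gamma'$ as long as its homogenization stays hyperbolic. We show that it stays strictly hyperbolic.

If not, let $\tau>0$ be the first time of failure. The homogenization of $p_\tau$ is still hyperbolic. As the top part has not changed, there is a real $w$ such that $s\mapsto p_\tau(w+sc_0)$ has a root of multiplicity $k\geq2$ at $0$. Let $q$ be the lowest homogeneous part of $p_\tau(w+\cdot)$. It is a limit of rescalings of $p_\tau$, so it has no zeros in $\R^m+i\Gamma'$, and hence none in $\Gamma'$. In particular $q(c_0)\neq0$, so $q$ has degree $k$. As $\epsilon\downarrow0$,
\[\epsilon^{-k}p_{\tau-\epsilon^2}(w+\epsilon sc_0)\longrightarrow(e^Dq)(sc_0)=q(c_0)s^k+Dq(c_0)s^{k-2}+\cdots.\]
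The limit has only real roots. The sum of their squares is non-negative, so $Dq(c_0)/q(c_0)\leq0$.

On the other hand, for $v=\sum u_kc_k$ with $|u|=1$ we can write
\[q(c_0+sv)=q(c_0)\prod_{j=1}^k(1+s\lambda_j),\qquad -1<\lambda_j<1.\]
Then $\partial_v^2q(c_0)/q(c_0)=(\sum\lambda_j)^2-\sum\lambda_j^2<k(k-1)$. The sum $\sum\lambda_j$ is linear in $u$. After a rotation of $\R^r$, which leaves $D$ unchanged, it vanishes for $v=c_2,\dotsc,c_r$, and for these $v$ the ratio is at most $0$. Since $\partial_{c_0}^2q(c_0)=k(k-1)q(c_0)$, we get $Dq(c_0)/q(c_0)>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LY}]
Use $2s_x\cdot s_y=|s_x+s_y|^2-|s_x|^2-|s_y|^2$ and absorb the last two terms into the single-spin measures, which remain in our class. Up to a constant,
\begin{equation}\label{HS}
Z(h)=\prod_{\{x,y\}}\exp\Big(\frac{J_{xy}}2\sum_{\alpha=1}^N\big(\partial_{h_x^\alpha}+\partial_{h_y^\alpha}\big)^2\Big)\prod_x\phi_x(h_x\cdot h_x).
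\end{equation}
Here $\phi_x(\zeta)=\prod_j(1+\gamma_{x,j}\zeta)$, with $\gamma_{x,j}>0$ and $\sum_j\gamma_{x,j}<\infty$. For the sphere this is the product formula for Bessel functions. For the quartic measure it is proved in \cite{KM}; see \cite[Proposition 2.3]{koz}.

The substitution $z=(ih^1,h^\perp)$ takes $\Omega$ to the tube over the forward light cone. On this tube $(z^1)^2-z^\perp\cdot z^\perp\notin[0,\infty)$, because a real vector that is Lorentz-orthogonal to a timelike one is spacelike or zero. So no factor $1+\gamma h\cdot h$ vanishes on $\Omega$. In the variables $z$, each exponential in (\ref{HS}) has the form of Proposition \ref{flow}. Truncating the products $\phi_x$ therefore gives real invariant polynomials with no zeros in $\Omega^V$.

The operator in (\ref{HS}) is a Gaussian convolution, and the truncations are bounded by $\phi_x(|\zeta|)\leq C_\epsilon e^{\epsilon|\zeta|}$ for every $\epsilon>0$. So these polynomials converge locally uniformly to $Z$, and Hurwitz's theorem finishes the proof.
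\end{proof}

\section{Stable measures from vector spins}

Put $a_x=(s^1_x+is^2_x)/\sqrt2$, so that $\la a_x\bar a_y\ra=G_{xy}$. We write
\[a(f)=\sum f_xa_x,\qquad\bar a(f)=\sum f_x\bar a_x,\qquad G(f,g)=\sum f_xG_{xy}g_y.\]
Given all the $|a_x|$ and $s^3_x,\dotsc,s^N_x$, the arguments of the $a_x$ form a plane rotor ferromagnet, with weight $\exp\sum_{x,y}J_{xy}a_x\bar a_y$. Expanding this exponential shows that every monomial in the $a_x$ and $\bar a_x$ has non-negative conditional expectation.

\begin{prop}\label{tstable}
For $f\geq0$, the function
\[P(w)=\la e^{a(f)+\bar a(w)}\ra=\sum_{k\geq0}\frac{\la a(f)^k\bar a(w)^k\ra}{(k!)^2},\qquad w\in\C^V,\]
is t-stable and has non-negative coefficients.
\end{prop}

\begin{proof}
The exponent $a(u)+\bar a(w)$ corresponds to the field
\[h_x=2^{-1/2}\big(u_x+w_x,\ i(u_x-w_x),\ 0,\dotsc,0\big),\]
which lies in $\Omega$ exactly when $\Re u_x>0$ and $\Re w_x>0$. In the variables $(u,w)$, let $Z_n$ be the polynomials of Theorem \ref{LY}. By $O(2)$ invariance they have real coefficients and satisfy $Z_n(tu,w/t)=Z_n(u,w)$.

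Suppose $f>0$ and $\Im w_x>0$ for all $x$. Take $t=e^{i\alpha}$ with $\alpha$ slightly less than $\pi/2$. Then $tf_x$ and $w_x/t$ all have positive real part, so $Z_n(f,w)\neq0$. Thus $P$ is a limit of real stable polynomials. The case $f\geq0$ follows by another limit.
\end{proof}

So $P(\epsilon w)/P(\epsilon\mathbf 1)$ is the generating function of a t-stable measure on $\N^V$, for every $\epsilon>0$. The two parts of Theorem \ref{LVthm} now bound correlations by their Gaussian values.

\begin{cor}
For $f,g\geq0$, $k\geq1$ and $x,y\in V$,
\begin{align}
\la a(f)^k\bar a(g)^k\ra&\leq k!\,G(f,g)^k,\label{wick}\\
\la a(f)^2\bar a_x\bar a_y\ra&\leq2\,G(f,\delta_x)\,G(f,\delta_y).\label{ray}
\end{align}
\end{cor}

\begin{proof}
The function $t\mapsto P(tg)$ is t-stable and equals $1$ at $0$. By Theorem \ref{LVthm} it has the form $e^{\gamma_0t}\prod_j(1+\gamma_jt)$, with all $\gamma_j\geq0$ and $\sum_{j\geq0}\gamma_j=G(f,g)$. Its $k$-th coefficient is therefore at most $G(f,g)^k/k!$. This gives (\ref{wick}), and with it the case $x=y$ of (\ref{ray}).

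For $x\neq y$, negative correlation says that $P\,\partial_x\partial_yP\leq\partial_xP\,\partial_yP$ at $\epsilon\mathbf1$. Letting $\epsilon\downarrow0$ gives (\ref{ray}).
\end{proof}

\subsection{Simon's inequality}

Let $A(ij;kl)=\la s^1_is^1_js^2_ks^2_l\ra$. Given the absolute values of all components, the signs of the different components are independent Ising ferromagnets, so $A\geq0$. By $O(N)$ invariance,
\begin{equation}\label{tensor}
\la s_i^\alpha s_j^\beta s_k^\gamma s_l^\delta\ra=\delta^{\alpha\beta}\delta^{\gamma\delta}A(ij;kl)+\delta^{\alpha\gamma}\delta^{\beta\delta}A(ik;jl)+\delta^{\alpha\delta}\delta^{\beta\gamma}A(il;jk).
\end{equation}

\begin{prop}\label{four}
For all $u,v,x,y$,
\[A(ux;yv)+A(uy;xv)\leq\Big(\sqrt{G_{ux}G_{yv}}+\sqrt{G_{uy}G_{xv}}\Big)^2.\]
\end{prop}

\begin{proof}
By (\ref{tensor}) the left side is $\la a_ua_v\bar a_x\bar a_y\ra$. Apply (\ref{ray}) with $f=t\delta_u+t^{-1}\delta_v$, and discard the non-negative terms containing $a_u^2$ or $a_v^2$. This gives
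\[\la a_ua_v\bar a_x\bar a_y\ra\leq(tG_{ux}+t^{-1}G_{vx})(tG_{uy}+t^{-1}G_{vy}).\]
Now take the infimum over $t>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simon}]
We use the Ward identity of \cite{AS}. Rotate the spins in $B$ through a common angle in the plane of the first two components. This change of variables preserves $\prod\nu(ds_x)$. Applying it to the integral that defines $\la s^2_us^1_v\ra$, and differentiating at angle $0$, gives
\[G_{uv}=\sum_{x\in B,\ y\notin B}J_{xy}\big[A(ux;yv)-A(uy;xv)\big].\]
Since $A\geq0$, Proposition \ref{four} bounds each bracket.
\end{proof}

\subsection{Periodic states}

Let $G_M$ be the two-point function on the torus of side $M>2R+2$, and put
\[\psi_M(R)=2J\sum_{x\in\Lambda_R,\ y\notin\Lambda_R,\ x\sim y}\big(G_M(x)+G_M(y)\big).\]
Define $\psi(R)$ in the same way in a periodic state. For $|v|>R$, Theorem \ref{simon} gives $G_M(v)\leq\psi_M(R)\max_{|z|\leq R+1}G_M(v-z)$. Iterating, we find that
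\begin{equation}\label{exp}
\psi_M(R)\leq\theta<1\quad\mbox{implies}\quad G_M(v)\leq G_M(0)\,\theta^{\lfloor|v|/(R+1)\rfloor}.
\end{equation}
In a periodic state of finite susceptibility, $\psi(R)\to0$. So $G_M$ decays exponentially, uniformly along the defining sequence, and the infrared bound \cite{FSS} passes to the limit:
\begin{equation}\label{IR}
0\leq\widehat G(k)\leq\frac1{J\,\mathcal E(k)},\qquad\mathcal E(k)=2\sum_{j=1}^d(1-\cos k_j).
\end{equation}
For $d\geq3$, integrating this gives $JG(0)\leq C_d$.

\begin{proof}[Proof of Corollary \ref{decay}]
We have $\psi(R)\leq4dJ\sum_{R\leq|x|\leq R+1}G(x)$, so the dichotomy follows from (\ref{exp}).

For unit spins $G(0)=1/N$. Hence $J_c>0$ by (\ref{exp}) with $R=0$, and $J_c<\infty$ by (\ref{IR}). By (\ref{tensor}), the derivative $dG_M(v)/dJ$ is the sum over edges $\{x,y\}$ of
\[N\big[A(0v;xy)-G_{0v}G_{xy}\big]+A(0x;vy)+A(0y;vx).\]
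By Proposition \ref{four} and $0\leq G\leq1$, this expression is at most $C_N(\sqrt{G_{0x}}+\sqrt{G_{0y}})$. So as long as $\psi_M(R)\leq3/4$ and $J\leq J_c+1$, (\ref{exp}) bounds $d\psi_M(R)/dJ$ from above uniformly in $M$. Thus there is a $\delta>0$, depending on $R$ but not on $M$, with the following property: if $\psi_M(R)\leq1/2$ at some $J\leq J_c$, then $\psi_M(R)\leq3/4$ on $[J,J+\delta]$.

It follows that no periodic state with $J\in(J_c-\delta,J_c)$ has $\psi(R)<1/2$. Otherwise every coupling up to $J+\delta$ would have a periodic state of finite susceptibility. Since $R$ is arbitrary, the susceptibility diverges as $J\uparrow J_c$.
\end{proof}

\section{Triviality}

The inequality (\ref{wick}) bounds the fourth moment from above. To prove Theorem \ref{triv} we need a matching lower bound, and the proofs in \cite{aiz,fro} obtain theirs from the second Griffiths inequality. We use that inequality only for the conditional rotor model of Section 3, and then average by Jensen's inequality. The price is an error term that is a {\it product} of conditional expectations, to which (\ref{wick}) does not apply. The main task is to bound this product by single conditional expectations.

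Write $\la\cdot\ra_q$ for the conditional expectation when $|a_x|^2=q_x$, and $\E$ for the average over $q$. Let $\Xi(q)$ be the conditional partition function, with $\Xi(q)=0$ if some $q_x<0$, and put $z(\ell)=\Xi(q-\ell)/\Xi(q)$. Ginibre's inequality \cite{ginibre} says that $\la\cos m\cdot\theta\,\cos m'\cdot\theta\ra\geq\la\cos m\cdot\theta\ra\la\cos m'\cdot\theta\ra$ in a plane rotor ferromagnet, for all $m,m'\in\Z^V$. It shows that $\log\Xi$ has non-negative mixed second derivatives, and so we have:
\begin{enumerate}
\item[(G1)] $z(\ell)z(\ell')\leq z(\ell+\ell')$ if $\ell,\ell'\geq0$ have disjoint supports;
\item[(G2)] $\la a_x\bar a_y\ra_q$ is increasing in $q$.
\end{enumerate}

We use the random walk representation of \cite{BFS}. A {\it path} $\gamma$ is a sequence of sites $x_0,\dotsc,x_n$, with $n\geq0$, together with holding times $\tau_0,\dotsc,\tau_n>0$. Let $\ell(\gamma)_x$ be the total time it spends at $x$. Define the measure
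\[m_{f,g}(d\gamma)=f_{x_0}\,g_{x_n}\prod_{j=1}^nJ_{x_{j-1}x_j}\ d\tau_0\cdots d\tau_n.\]
Then
\begin{equation}\label{walk}
\la a(f)^k\bar a(g)^k\ra_q=k!\int z\big(\ell(\gamma_1)+\cdots+\ell(\gamma_k)\big)\prod_{j=1}^km_{f,g}(d\gamma_j).
\end{equation}
To see this, let $\mathrm{Av}_q$ be the average over the circle $|a|^2=q$. Checking on monomials shows that $\mathrm{Av}_q[\bar aH]=\int_0^q\mathrm{Av}_{q-\tau}[\partial H/\partial a]\,d\tau$. Apply this repeatedly to each factor $\bar a$. The expansion converges because the holding times sum to at most $\sum_xq_x$.

From now on the couplings are nearest-neighbor, and $g_x$ is the indicator of $x$ and its neighbors. Fix $F\geq0$, $F\neq0$, and set
\[Q_x=a(F)\,\bar a(g_x),\qquad W_k(x)=\la Q_x^k\ra_q.\]

\begin{prop}\label{cross}
If $0\leq f,f'\leq F$, then
\[2\la a(f)\bar a(f')\ra_q^2-\la a(f)^2\bar a(f')^2\ra_q\leq2\sum_xW_1(x)\sum_{k=1}^3J^{k-1}F_x^{3-k}\,W_k(x).\]
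\end{prop}

\begin{proof}
By (\ref{walk}) and (G1), the left side is at most $2I$, where
\[I=\iint1_{\{\gamma\mbox{\scriptsize\ meets }\gamma'\}}\,z(\ell(\gamma))\,z(\ell(\gamma'))\,m_{F,F}(d\gamma)\,m_{F,F}(d\gamma').\]
As in \cite{fro}, let $x$ be the first site of $\gamma$ that lies on $\gamma'$. Cut $\gamma$ into the part $\gamma_1$ before this visit, which may be empty, and the part $\gamma_2$ that starts at $x$. Integrating over all $\gamma_2$ replaces $z(\ell(\gamma))$ by
\[z(\ell(\gamma_1))\,\la a_x\bar a(F)\ra_{q-\ell(\gamma_1)}\leq z(\ell(\gamma_1))\,W_1(x),\]
where we used (G2). Since $\gamma_1$ avoids $\gamma'$, (G1) bounds $z(\ell(\gamma_1))z(\ell(\gamma'))$ by $z(\ell(\gamma_1)+\ell(\gamma'))$.

Next cut $\gamma'$ just after its first visit to $x$. This gives a path $\gamma_3$ that ends at $x$, and a remainder $\gamma_4$, possibly empty, which we reverse. Each of $\gamma_1$ and $\gamma_4$ either is empty and contributes a factor $F_x$, or ends at a neighbor of $x$ and contributes a factor $J$. Dropping all other constraints and using (\ref{walk}), we get
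\[I\leq\sum_xW_1(x)\Big[J^2\,\frac{W_3(x)}{3!}+2JF_x\,\frac{W_2(x)}{2!}+F_x^2\,W_1(x)\Big].\qedhere\]
\end{proof}

Bounding the factor $W_1$ by H\"older's inequality alone would give triviality for $d\geq7$. To reach $d=6$ we show that $W_1$ can be large only when $W_4$ is large too. The tool is an inequality of Regev and Stephens-Davidowitz \cite{RS}. For a lattice $\mathcal L$ in a Euclidean space, let $\rho(y)=\sum_{v\in\mathcal L+y}e^{-|v|^2}/\sum_{v\in\mathcal L}e^{-|v|^2}$. Then
\begin{equation}\label{RSD}
\rho(y)^2\rho(y')^2\leq\rho(y+y')\,\rho(y-y').
\end{equation}
(The lattice need not have full rank, since the components orthogonal to it contribute equally to both sides.) The idea of applying (\ref{RSD}) to rotors through mixtures of Villain models comes from \cite{AHPS}.

\begin{prop}\label{double}
Let $Q=\sum_mc_me^{im\cdot\theta}$ be a trigonometric polynomial with all $c_m\geq0$. In any plane rotor ferromagnet, $\la Q\ra^4\leq\la Q^2\ra\,\la|Q|^2\ra$.
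\end{prop}

\begin{proof}
First consider a Villain model, in which the edge $e=\{x,y\}$ has weight $\sum_ne^{-t_en^2/2}e^{in(\theta_x-\theta_y)}$. Let $\mathcal L$ be the lattice of divergence-free integer flows, with squared norm $\sum t_en_e^2/2$. Then $r(m)=\la e^{im\cdot\theta}\ra$ equals $\rho(n)$ for any integer flow $n$ with divergence $-m$, and it is $0$ if there is no such flow. By (\ref{RSD}) and the Cauchy--Schwarz inequality,
\[\la Q\ra^2\leq\sum_{m,m'}c_mc_{m'}\sqrt{r(m+m')\,r(m-m')}\leq\sqrt{\la Q^2\ra\la|Q|^2\ra}.\]

Hartman and Watson \cite{HW} showed that for $K>0$, the weight $e^{K\cos\theta}$ is a positive mixture over $t$ of Villain weights. A rotor ferromagnet is therefore a mixture of Villain models. Average the inequality $\la Q\ra\leq\la Q^2\ra^{1/4}\la|Q|^2\ra^{1/4}$ over this mixture, and apply H\"older's inequality.
\end{proof}

Below, $C$ denotes constants that depend only on $d$. Put $\sigma^2=G(F,F)$ and $\epsilon_x=G(F,g_x)/\sigma$.

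\begin{prop}\label{defect}
On a torus, suppose that $1/2\leq G_M(0)\leq2$ and $J\leq C$. If $0\leq f,f'\leq F$, then
\[0\leq2G(f,f')^2-\la a(f)^2\bar a(f')^2\ra\leq C\sigma^4\sum_x\epsilon_x^{3+1/20}.\]
\end{prop}

\begin{proof}
The first inequality is (\ref{wick}). For the second, Jensen's inequality gives $G(f,f')^2\leq\E\la a(f)\bar a(f')\ra_q^2$. So it suffices to average the right side of Proposition \ref{cross}.

Fix $x$ and drop it from the notation. Since $G\geq0$, we have $F_x\leq2\sigma\epsilon$. The Cauchy--Schwarz inequality gives $\epsilon\leq C$. Let $M_p=\la|Q|^p\ra_q$. By (\ref{wick}) and Cauchy--Schwarz,
\begin{equation}\label{moments}
\E W_k\leq k!\,(\sigma\epsilon)^k,\qquad\E M_p\leq p!\,(C\sigma)^p.
\end{equation}
Applying Proposition \ref{double} to $Q$ and then to $Q^2$ gives
\[W_1^{16}\leq W_2^4M_2^4\leq W_4\,M_4\,M_2^4.\]
Let $k\in\{1,2,3\}$. We have $0\leq W_k\leq M_k$, and $(M_4M_2^4)^{15}M_k^{16}\leq M_{180+16k}$. So H\"older's inequality and (\ref{moments}) yield
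\[\E[W_1^{15}W_k]\leq(\E W_4)^{15/16}\,(\E M_{180+16k})^{1/16}\leq C\sigma^{15+k}\epsilon^{15/4}.\]
A second use of H\"older's inequality gives
\[\E[W_1W_k]\leq(\E W_k)^{14/15}\big(\E[W_1^{15}W_k]\big)^{1/15}\leq C\sigma^{k+1}\epsilon^{14k/15+1/4}.\]
Multiplying by $F_x^{3-k}$, we obtain at most $C\sigma^4\epsilon^{3+1/4-k/15}$, which is at most $C\sigma^4\epsilon^{3+1/20}$.
\end{proof}

The dimension enters only in the next step. Note first that $\Lambda_{2R}$ is covered by $2^d$ translates of $\Lambda_R$. Since $G\geq0$, the triangle inequality gives
\begin{equation}\label{doubling}
\Sigma_R\leq\Sigma_{2R}\leq4^d\,\Sigma_R.
\end{equation}

\begin{prop}\label{rate}
Let $d\geq6$ and $R\geq1$. In a disordered state, if $0\leq f,f'\leq1_{\Lambda_R}$, then
\[0\leq2G(f,f')^2-\la a(f)^2\bar a(f')^2\ra\leq C\,\Sigma_R^2\,R^{-(d-2)/40}.\]
\end{prop}

\begin{proof}
The inequality survives limits in moments, so we may assume that the state is periodic with finite susceptibility. It is also unchanged by rescaling the spins, so we may take $G(0)=1$. Then $J\leq C$ by (\ref{IR}). Moreover,
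\begin{equation}\label{IR2}
\widehat G(k)\leq C/\mathcal E(k).
\end{equation}
For $J\geq1/(16d)$ this is (\ref{IR}). For smaller $J$ we have $\psi(0)\leq8dJ<1/2$, and (\ref{exp}) gives $\widehat G\leq C$.

Take $F=1_{\Lambda_R}$, so that $\sigma^2=\Sigma_R$. Since $G_M$ decays exponentially, uniformly along the defining sequence, Proposition \ref{defect} passes to the limit $M\to\infty$. Let $\chi=G*F$, so that $\sigma\epsilon_x$ is a sum of $2d+1$ values of $\chi$. By (\ref{IR2}),
\[\|\nabla\chi\|_2^2=\int\mathcal E\,\widehat G^2|\widehat F|^2\,\frac{dk}{(2\pi)^d}\leq C\sigma^2.\]
The Sobolev inequality on $\Z^d$ now gives
\begin{equation}\label{sob}
\|\chi\|_{2d/(d-2)}\leq C\sigma.
\end{equation}
For $d\geq6$ we have $2d/(d-2)\leq3$, and hence $\sum_x\epsilon_x^3\leq C$.

It remains to bound $\max_x\epsilon_x$. By (\ref{sob}),
\[\sigma^2=\sum_xF_x\chi_x\leq\|F\|_{2d/(d+2)}\,C\sigma,\]
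so $\sigma\leq CR^{(d+2)/2}$. By translation invariance and (\ref{doubling}),
\[|\Lambda_R|\,\chi_x=\sum_{y\in\Lambda_R}G(\delta_{x+y},1_{\Lambda_R+y})\leq G(1_{x+\Lambda_R},1_{\Lambda_{2R}})\leq\sqrt{\Sigma_R\Sigma_{2R}}\leq C\sigma^2.\]
Thus $\epsilon_x\leq C\sigma R^{-d}\leq CR^{-(d-2)/2}$, and $\sum_x\epsilon_x^{3+1/20}\leq CR^{-(d-2)/40}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{triv}]
Let $f\geq0$ have finite support, and put $\Phi=\sum f_xs^1_x$. Rotation invariance gives $\la\Phi^{2k}\ra=2^{-k}\binom{2k}k\la|a(f)|^{2k}\ra$. With $k=2$, the first assertion follows from Proposition \ref{rate}. For general $k$, (\ref{wick}) gives
\begin{equation}\label{subg}
\la\Phi^{2k}\ra\leq(2k-1)!!\,\la\Phi^2\ra^k.
\end{equation}

For the second assertion, let $f_1,\dotsc,f_n\geq0$ be continuous with compact support, and consider the random vectors $\Sigma_L^{-1/2}\sum_xf_j(x/L)s_x$. By (\ref{subg}) and (\ref{doubling}) they have uniformly sub-Gaussian tails. So it suffices to show that every subsequential limit $(\xi_1,\dotsc,\xi_n)$ is Gaussian. Its Laplace transform $\mathcal Z(h)=\E\exp\sum_jh_j\cdot\xi_j$ is entire of order at most $2$. It has no zeros in $\Omega^n$, by Theorem \ref{LY} and Hurwitz's theorem.

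We first show that all fourth cumulants vanish. For $u\in\R^n$ put $\xi(u)=\sum u_j\xi_j$. Let $K(u_1,u_2;u_3,u_4)$ be the joint cumulant of $\xi^1(u_1),\xi^1(u_2),\xi^2(u_3),\xi^2(u_4)$. As in (\ref{tensor}), $K$ determines every fourth cumulant. It is symmetric within each pair of arguments and under exchange of the two pairs.

In the limit, Proposition \ref{rate} and (\ref{doubling}) say that $K(u,v;u,v)=0$ for $u,v\geq0$. Being a polynomial identity, this holds for all $u,v$. Polarizing it shows that $K$ is antisymmetric in its second and fourth arguments. A tensor with this property that is also symmetric in its first two arguments must vanish.

Finally we argue as Newman did for $N=1$ \cite{newman}. Take $h_j=(t_j,iv_j)$, with $t_j$ and $v_j$ real and $|v_j|<t_j$. The function $t\mapsto\mathcal Z(th)$ is even and has no zeros with $\Re t\neq0$. By Hadamard's theorem,
\[\mathcal Z(th)=e^{ct^2}\prod_k(1+\gamma_kt^2)e^{-\gamma_kt^2},\qquad\gamma_k>0.\]
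The fourth cumulant of $\sum h_j\cdot\xi_j$ is $-12\sum\gamma_k^2$, and it is zero, so the product is empty. Hence
\[\mathcal Z(h)=\exp\Big(\tfrac12\E\big(\textstyle\sum_jh_j\cdot\xi_j\big)^2\Big)\]
for all such $h$, and then for all $h$ by analytic continuation.
\end{proof}

\begin{rem}\label{five}
Proposition \ref{defect} holds in every dimension. For $d=5$, however, (\ref{sob}) controls only $\sum\epsilon_x^{10/3}$, so an exponent larger than $10/3$ would be needed in place of $3+1/20$. We have not been able to obtain one, and we leave the case $d=5$ open.
\end{rem}

\end{document}
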